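\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title{Constructing quadratic twists of rank at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every elliptic curve over $\Q$ with full rational $2$-torsion has infinitely many quadratic twists of rank at least $3$. We prove the same, with no hypothesis on torsion, for every elliptic curve with $j\neq 0,1728$ over a global field (of characteristic different from $2,3$) in which $-1$ is a sum of two squares. If the field contains the twelfth roots of unity, the result holds for all elliptic curves. The constructions are explicit and unconditional.
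\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the question of whether a given elliptic curve $E$ over a global field $k$ has infinitely many quadratic twists of Mordell--Weil rank at least $3$. We show that it does in each of the following cases, where $\operatorname{char}(k)\neq 2,3$:
\begin{itemize}
\item $k=\Q$ and $E[2]\subseteq E(\Q)$ (Theorem \ref{thm:TwoTorsion});
\item $j(E)\neq 0,1728$ and $-1$ is a sum of two squares in $k$, as happens for $\Q(i)$, for $\Q(\sqrt{-3})$ and for all global function fields (Theorem \ref{thm:AllCurves});
\item $k$ contains a primitive twelfth root of unity and $E$ is arbitrary (Theorem \ref{thm:AllCurves}).
\end{itemize}
We do not settle the question for a general curve over $\Q$. For such a curve we obtain infinitely many $d$ for which $E^d$ has rank at least $2$ and $E^{-d}$ has rank at least $1$ (Corollary \ref{cor:TwoPlusOne}).

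The earlier results are as follows. Gouv\^ea and Mazur \cite{GM} produced many twists of rank at least $2$ under the parity conjecture. Mestre \cite{Me92} showed unconditionally that every curve with $j\ne 0,1728$ has a twist of rank at least $2$ over $k(t)$; the resulting twists over $\Q$ were counted by Stewart and Top \cite{ST} and by Xarles \cite{Xa}. Rank $3$ was known for special families, due to Stewart and Top \cite[Theorem 6]{ST}, Mestre \cite{Me98}, and Rubin and Silverberg \cite{RS01}, and for some special curves one can reach rank $4$ \cite{Me98,RS07}. The rank $3$ families of \cite[\S4]{RS01} consist of the twists of $y^2=x(x-1)(x-\lambda)$ with $\lambda$ of one of the forms
\[
c^2,\qquad -2c^2,\qquad \frac{1-c^2}{c^2+2},\qquad \frac{c(c-2)}{c^2+1}\qquad (c\in\Q),
\]
so that $\lambda$ is confined to a thin set. Theorem \ref{thm:TwoTorsion} covers every $\lambda$. Kuwata \cite{Ku} studied the problem over number fields and gave an example of rank $3$ over $\Q(\sqrt{-3})(t)$. Recent accounts of the subject can be found in \cite[\S1.1]{CKL} and \cite{Na}. To our knowledge, there was no number field over which Mestre's bound had been improved for a general elliptic curve.

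The difficulty is to make three values of the cubic defining $E$ agree modulo squares. One can always force this by adjoining two square roots to a rational function field, as in \cite{Me98,RS01}, but the curve so obtained usually has large genus, and when its genus is small it need not have rational points. We give two constructions in which both problems can be controlled. In the first the base curve is a conic that does not depend on $E$. In the second it is a curve of genus one that comes with a point of infinite order.

In Section \ref{sect:Spec} we collect what we need in order to pass from twists over function fields to twists over $k$. Section \ref{sect:Main} contains the constructions and the proofs of the theorems, and Section \ref{sect:Examples} works out two examples.

\subsection*{Notation}
We denote by $k$ a field of characteristic different from $2$ and $3$, and by $\kbar$ an algebraic closure. Curves are smooth, projective and geometrically connected, although we often describe them by affine equations. The elliptic curve $E/k$ is given by $y^2=f(x)$ with $f$ a monic cubic. For $d\ne0$ in an extension of $k$, the twist $E^d$ is the curve $dy^2=f(x)$. When we speak of infinitely many twists, or of infinitely many $d\in k^\times$, we mean infinitely many classes in $k^\times/k^{\times2}$.

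\subsection{Twists and double covers}\label{sect:Covers}
We recall the standard description of the points of a twist over a function field (see \cite[\S4]{ST}). Let $X/k$ be a curve and let $D\in k(X)^\times$ be a function that is not a square in $\kbar(X)$. Let $C\to X_{\kbar}$ be the double cover obtained by adjoining $\sqrt D$, and let $\iota$ be its involution. A point $P=(x,y)\in E^D(k(X))$ defines a morphism
\[
\varphi_P=(x,\sqrt D\,y):C\to E_{\kbar},\qquad \varphi_P\circ\iota=-\varphi_P,
\]
and $P\mapsto\varphi_P$ is an injective homomorphism. Hence $P$ is a torsion point if and only if $\varphi_P$ is constant, and in that case $2P=0$. We put $\omega(P)=dx/y\in\Omega^1_{k(X)/k}$ if $2P\neq0$, and $\omega(P)=0$ otherwise. As $\omega(P)/\sqrt D$ is the pullback by $\varphi_P$ of an invariant differential, the map $\omega$ is additive.

\begin{lemma}\label{lem:Differentials}
Let $\mathcal O\subseteq\operatorname{End}_k(E)$ be a subring which is a principal ideal domain, and let $P_1,\dots,P_r\in E^D(k(X))$. If $\omega(P_1),\dots,\omega(P_r)$ are linearly independent over $k$, then $P_1,\dots,P_r$ are linearly independent over $\mathcal O$.
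\end{lemma}

\begin{proof}
The ring $\mathcal O$ acts on invariant differentials through a ring homomorphism $\chi:\mathcal O\to k$. Divide the coefficients of a nontrivial relation by their greatest common divisor. We obtain elements $\eta_i\in\mathcal O$ which generate the unit ideal and for which $\sum\eta_iP_i$ is torsion. Then $\sum\chi(\eta_i)\omega(P_i)=0$, and the $\chi(\eta_i)$ are not all zero.
\end{proof}

\section{Specialization of twists}\label{sect:Spec}
In this section $k$ is a global field and $X,D,C$ are as in \S\ref{sect:Covers}. The results are known. The first is a case of Silverman's specialization theorem \cite[Theorem C]{Si}; we include the argument of Dem'yanenko and Manin (see \cite[\S5.2]{Se}), which works over every global field.

\begin{proposition}\label{prop:Spec}
Let $P_1,\dots,P_r\in E^D(k(X))$ be linearly independent over $\Z$. For all but finitely many $u\in X(k)$, the points $P_1(u),\dots,P_r(u)\in E^{D(u)}(k)$ are linearly independent over $\Z$.
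\end{proposition}

\begin{proof}
Write $\varphi_i=\varphi_{P_i}$. The degree is an integer-valued quadratic form on the lattice spanned by the $\varphi_i$. It is positive definite, because no nonzero element of this lattice is constant. Let $M$ be its Gram matrix.

Let $\hat h$ be the canonical height on $E$ attached to the origin. Choose a divisor of positive degree on $X$, and let $h_C$ be a height attached to its pullback to $C$, divided by the degree of the pullback. By the quasi-equivalence of heights on a curve \cite[Chapter 4, \S3]{La}, for every morphism $\varphi:C\to E_{\kbar}$ we have $\hat h(\varphi(c))/h_C(c)\to\deg\varphi$ as $h_C(c)\to\infty$. Apply this to the $\varphi_i$ and to their pairwise sums. The height pairing matrix of the points $\varphi_i(c)$, divided by $h_C(c)$, then tends to $M$, so these points are independent when $h_C(c)$ is large.

Discard the finitely many $u$ at which $D$ vanishes or at which $D$ or a coordinate of some $P_i$ has a pole. If $c$ lies above one of the remaining $u\in X(k)$, the isomorphism $E^{D(u)}_{\kbar}\to E_{\kbar}$ determined by $c$ takes $P_i(u)$ to $\varphi_i(c)$. The claim follows, since $X(k)$ has finitely many points of bounded height.
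\end{proof}

\begin{lemma}\label{lem:Classes}
The nonzero values $D(u)$, for $u\in X(k)$, represent infinitely many classes in $k^\times/k^{\times2}$ in each of the following cases:
\begin{enumerate}[(a)]
\item $X=\PP^1$;
\item $k$ is a number field, $X$ has genus one, $X(k)$ is infinite and $D$ has a simple zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_1,\dots,d_l\in k^\times$. In case (a) the polynomials $Y^2-d_iD$ are separable and irreducible over $k(t)$, and by Hilbert's irreducibility theorem they have a common irreducible specialization. In case (b) the curves $Y^2=d_iD$ are ramified double covers of $X$. They have genus at least $2$, hence finitely many $k$-points by Faltings's theorem \cite{Fa}. In both cases some $D(u)$ lies outside the classes of the $d_i$.
\end{proof}

Over $\Q$ there is a quantitative form of part (a).

\begin{theorem}[{\cite[Theorem 2]{ST}}]\label{thm:ST}
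Let $G$ be a binary form of degree $2e\geq4$ with integer coefficients and without repeated factors. For large $B$, the number of squarefree integers $d$ with $|d|\le B$ for which $G(t_0,t_1)=dy^2$ has a solution in integers with $y\neq0$ is $\gg B^{1/e}/(\log B)^2$.
\end{theorem}

\section{Constructing the twists}\label{sect:Main}
We begin with the constructions in which the base curve $X$ has genus zero, since they require no hypothesis on the torsion of $E$. Curves with rational $2$-torsion are treated in \S\ref{sect:TwoTorsion}.

\subsection{The case $j\neq0,1728$}\label{sect:General}
Write $f(x)=x^3+ax+b$, so that $ab\neq0$.

\subsubsection{A hyperelliptic curve of genus $11$}
Fix $\alpha=(\alpha_1,\alpha_2,\alpha_3)\in(k^\times)^3$ and consider the conic
\[
Q_\alpha:\ \alpha_1w_1^2+\alpha_2w_2^2+\alpha_3w_3^2=0 .
\]
We set
\[
z_i=\alpha_iw_i^2,\qquad p=z_1z_2+z_2z_3+z_3z_1,\qquad q=z_1z_2z_3,\qquad F=ab\,(a^3q^2-b^2p^3).
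\]
Thus $F$ is a form of degree $12$ in the $w_i$. With $N=\alpha_1\alpha_2\alpha_3$ and $W=w_1w_2w_3$ we have $q=NW^2$. Define rational functions on $Q_\alpha$ by
\begin{equation}\label{eq:Points}
D=\frac{F}{NW^4},\qquad x_i=-\frac{b\,p\,z_i}{a\,q},\qquad y_i=\frac{\alpha_iw_i^3}{a^2NW}\qquad(i=1,2,3).
\end{equation}
As functions of $z_1/z_2$, the abscissae $x_1$ and $x_2$ are those of Mestre's rank $2$ construction \cite{Me92} (see also \cite[\S3]{RS01}). Writing them in this symmetric form exhibits a third one.

\begin{lemma}\label{lem:Branch}
The form $F$ vanishes at exactly $24$ points of $Q_\alpha(\kbar)$. These zeros are simple, and $W$ does not vanish at any of them. In particular $D$ is not a square in $\kbar(Q_\alpha)$.
\end{lemma}

\begin{proof}
At a point with $w_1=0$ we have $q=0$ and $p\neq0$. So $F$ is not identically zero on $Q_\alpha$, and it has $24$ zeros counted with multiplicity. If $(z_1,z_2,z_3)$ is an ordering of the roots of $f$, then $z_1+z_2+z_3=0$, $p=a$ and $q=-b$, whence $F=0$. No two of the six orderings are proportional, because a factor of proportionality $\mu$ would satisfy $\mu^2a=a$ and $\mu^3b=b$. The roots of $f$ are nonzero, so each ordering gives four points of $Q_\alpha(\kbar)$, all with $W\ne0$. We have thus found $24$ distinct zeros.
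\end{proof}

The double cover of $Q_\alpha$ attached to $D$ is therefore the curve of genus $11$
\[
C_\alpha:\ \begin{cases} Y^2=NF(w_1,w_2,w_3)\\ \alpha_1w_1^2+\alpha_2w_2^2+\alpha_3w_3^2=0.\end{cases}
\]

\begin{proposition}\label{prop:ThreePoints}
For $i=1,2,3$, the pair $P_i=(x_i,y_i)$ is a point of infinite order of $E^{\alpha_iD}(k(Q_\alpha))$. For each $\beta\in k^\times$, the points $P_i$ with $\alpha_i=\beta$ are linearly independent over $\Z$.
\end{proposition}

\begin{proof}
On $Q_\alpha$ the $z_i$ are the roots of $Z^3+pZ-q$, so that
\[
ax_i+b=\frac{b(q-pz_i)}{q}=\frac{bz_i^3}{q}.
\]
It follows that
\[
f(x_i)=z_i^3\left(\frac bq-\frac{b^3p^3}{a^3q^3}\right)=\frac{Fz_i^3}{a^4q^3}=\frac{F\alpha_i^3w_i^6}{a^4N^3W^6}=\alpha_iDy_i^2 .
\]
The function $x_1=-bp/(az_2z_3)$ has poles at the points with $w_2=0$, so it is not constant and $P_1$ has infinite order. The same argument applies to $P_2$ and $P_3$.

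Let $\sigma_i$ be the automorphism of $Q_\alpha$ that changes the sign of $w_i$. It fixes $D$, all the $x_l$, and $y_i$, and it changes the sign of $y_l$ for $l\neq i$. Hence $\sigma_i$ acts on $E^{\beta D}(k(Q_\alpha))$, and applying $1+\sigma_i$ to a relation $\sum_{\alpha_l=\beta} n_lP_l=0$ gives $2n_iP_i=0$ whenever $\alpha_i=\beta$. So all the $n_i$ vanish.
\end{proof}

\subsubsection{Choosing the conic}
The curves $C_\alpha$ are twists of one another. They are obtained from $C_{(1,1,1)}$ by substituting $\operatorname{diag}(\sqrt{\alpha_1},\sqrt{\alpha_2},\sqrt{\alpha_3})$ into both the conic and the branch form, and then twisting by the hyperelliptic involution; this is the description of twists in odd genus given by Lombardo and Lorenzo Garc\'ia \cite[\S3.2]{LL}. The useful twists are those whose conic has a rational point.

\begin{theorem}\label{thm:Simultaneous}
Let $E/k$ be an elliptic curve with $j(E)\neq0,1728$, and let $\alpha\in(k^\times)^3$ be such that $Q_\alpha(k)\neq\emptyset$. Denote by $m_i$ the number of indices $l$ with $\alpha_l=\alpha_i$.
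\begin{enumerate}[(a)]
\item There is a separable polynomial $g\in k[t]$ of degree $23$ or $24$ such that $\rk E^{\alpha_ig}(k(t))\geq m_i$ for $i=1,2,3$.
\item If $k$ is a global field, there are infinitely many $d\in k^\times$ such that $\rk E^{\alpha_id}(k)\geq m_i$ for $i=1,2,3$.
\item If $k=\Q$, the number of squarefree integers $d$ as in (b) with $|d|\leq B$ is $\gg B^{1/12}/(\log B)^2$ for large $B$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose an isomorphism $\PP^1\to Q_\alpha$; it is given by three binary quadratic forms. Substituting them into $NF$ gives a binary form $G$ of degree $24$, which has distinct roots by Lemma \ref{lem:Branch}. The polynomial $g(t)=G(t,1)$ differs from $D$ by a square in $k(t)$, so (a) follows from Proposition \ref{prop:ThreePoints}.

If $k$ is global, Proposition \ref{prop:Spec} shows that $d=g(u)$ satisfies the three inequalities for all but finitely many $u\in k$. The exceptions account for finitely many classes of $d$. Part (b) now follows from Lemma \ref{lem:Classes}(a), and part (c) from Theorem \ref{thm:ST}, after multiplying $G$ by a square to clear denominators.
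\end{proof}

The conic $Q_{(1,-1,1)}$ has points over every field, which gives the following.

\begin{corollary}\label{cor:TwoPlusOne}
Let $E$ be an elliptic curve with $j(E)\ne0,1728$ over a global field $k$. There are infinitely many $d\in k^\times$ with $\rk E^d(k)\geq2$ and $\rk E^{-d}(k)\geq1$.
\end{corollary}

\subsection{The cases $j=0$ and $j=1728$}\label{sect:CM}
Now let $f(x)=x^3+ax+b$ with $ab=0$. The formulas \eqref{eq:Points} degenerate, but once the extra automorphisms of $E$ are defined over $k$ it is enough to find two points with independent differentials. We obtain them from the tangent construction on the plane cubics $f(X_2)=y^2f(X_1)$, a pencil used by Kuwata and Wang \cite{KW} to produce rational points on Kummer surfaces.

\begin{proposition}\label{prop:CM}
If $j(E)\in\{0,1728\}$, there are a function $D\in k(t)^\times$, not a square in $\kbar(t)$, and points $P_1,P_2\in E^D(k(t))$ such that $\omega(P_1)$ and $\omega(P_2)$ are linearly independent over $k$.
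\end{proposition}

\begin{proof}
Put $x_1=t$ and let $(x_2,y_2)=2\cdot(t,1)$ on $E^{f(t)}$. Then $f(x_2)=y_2^2f(x_1)$ and $dx_2/y_2=2\,dt$. The function $x_2$ has simple poles at the roots of $f$, and $x_2=t/4+O(1)$ at infinity. Taylor's formula gives
\[
f\bigl(x+\tau\nu(x)\bigr)=f(x)\bigl(1+\tau+A(x)\tau^2+B(x)\tau^3\bigr),\qquad
\nu=\frac{f}{f'},\quad A=\frac{3xf}{f'^2},\quad B=\frac{f^2}{f'^3}.
\]
We set
\[
\tau=-\frac{A(x_1)-A(x_2)}{B(x_1)-B(x_2)},\qquad X_i=x_i+\tau\nu(x_i),
\]
so that $f(X_1)/f(x_1)=f(X_2)/f(x_2)$.

Let $e$ be a root of $f$. At $t=e$ we have $A(x_1)=B(x_1)=0$, $A(x_2)=1/3$ and $B(x_2)=1/27$. Thus $\tau$ is well defined and $\tau(e)=-9$, which gives
\begin{equation}\label{eq:AtRoot}
X_1=e-8(t-e)+O\bigl((t-e)^2\bigr),\qquad X_2=-2x_2+O(1).
\end{equation}
In particular $dX_1$ and $dX_2$ are nonzero. The function $D=f(X_1)$ is not a square in $\kbar(t)$, since there is no nonconstant map $\PP^1\to E$. The points $P_1=(X_1,1)$ and $P_2=(X_2,y_2)$ lie on $E^D$, and
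\[
\frac{\omega(P_1)}{\omega(P_2)}=\frac{\rho}{2},\qquad\text{where}\quad \rho=\frac{dX_1/dx_1}{dX_2/dx_2}.
\]
By \eqref{eq:AtRoot} we have $\rho(e)=4$, so it suffices to show that $\rho(\infty)\neq4$.

Suppose that $a=0$, and put $v_i=b/x_i^3$. Then $\nu(x_i)=x_i(1+v_i)/3$, $A(x_i)=(1+v_i)/3$ and $B(x_i)=(1+v_i)^2/27$, so $\tau=-9/(2+v_1+v_2)$. Both ratios $X_i/x_i$ take the value $-1/2$ at infinity, and $\rho(\infty)=1$.

Suppose that $b=0$, and put $v_i=a/x_i^2$. As power series in $v_i$ we have
\[
\frac{\nu(x_i)}{x_i}=\frac13+\frac{2v_i}{9}+\cdots,\qquad
A(x_i)=\frac13+\frac{v_i}{9}-\frac{v_i^2}{9}+\cdots,\qquad
B(x_i)=\frac1{27}+\frac{v_i}{27}-\frac{v_i^2}{81}+\cdots.
\]
Cancelling $v_1-v_2$, we find $\tau=-3+2(v_1+v_2)+O(t^{-4})$. Hence
\[
X_1=\tfrac23x_1v_2+O(t^{-3})=\frac{32a}{3t}+O(t^{-2}),\qquad
X_2=\tfrac23x_2v_1+O(t^{-3})=\frac{a}{6t}+O(t^{-2}),
\]
and $\rho(\infty)=64/4=16$. Neither $1$ nor $16$ equals $4$ in $k$.
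\end{proof}

Combining the two constructions we obtain our first main result.

\begin{theorem}\label{thm:AllCurves}
Let $k$ be a field of characteristic different from $2,3$ and let $E/k$ be an elliptic curve. Suppose that one of the following holds:
\begin{enumerate}[(a)]
\item $j(E)\neq0,1728$ and $-1$ is a sum of two squares in $k$;
\item $j(E)=0$ and $-3$ is a square in $k$;
\item $j(E)=1728$ and $-1$ is a square in $k$.
\end{enumerate}
Then $E$ has a nonconstant quadratic twist of rank at least $3$ over $k(t)$. If $k$ is a global field, $E$ has infinitely many quadratic twists of rank at least $3$ over $k$. In particular, this holds for every elliptic curve over a global field containing a primitive twelfth root of unity.
\end{theorem}

\begin{proof}
In case (a) the conic $Q_{(1,1,1)}$ has a $k$-point, and we apply Theorem \ref{thm:Simultaneous}. In cases (b) and (c) the ring $\operatorname{End}_k(E)$ contains the principal ideal domain $\Z[(1+\sqrt{-3})/2]$ or $\Z[i]$, respectively. By Lemma \ref{lem:Differentials} the two points of Proposition \ref{prop:CM} are independent over this ring, so $\rk E^D(k(t))\geq4$. For global $k$ we conclude by Proposition \ref{prop:Spec} and Lemma \ref{lem:Classes}(a).
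\end{proof}

\begin{remark}
By the Hasse--Minkowski theorem, $-1$ is a sum of two squares in a number field $k$ if and only if $k$ is totally imaginary and all its local degrees above $2$ are even. Over $\Q$ the conic $Q_\alpha$ can have points only if the $\alpha_i$ do not all have the same sign, and then the three points of Proposition \ref{prop:ThreePoints} do not lie on the same twist. A different base curve is therefore needed.
\end{remark}

\subsection{The case of rational $2$-torsion}\label{sect:TwoTorsion}
Let $k$ be a number field and let $f(x)=x(x-r)(x-s)$, with $r,s\in k^\times$ distinct. We set
\[
m=r+s,\qquad n=rs,\qquad \delta=(r-s)^2=m^2-4n,\qquad \kappa=\delta/n .
\]

\subsubsection{A base curve of genus one}
The solutions $\xi\neq x$ of $f(\xi)=f(x)$ are
\[
\xi=\frac{m-x\pm\sqrt{h(x)}}{2},\qquad h(x)=-3x^2+2mx+\delta .
\]
The conic $z^2=h(x)$ thus carries a twist of rank at least $2$. This is due to Mestre \cite{Me92} and to Stewart and Top \cite[Theorem 4]{ST}; see \cite[Theorem 1]{Xa}. Translation by $(0,0)$ acts on the $x$-line by $x\mapsto\tilde x=n/x$, and $f(\tilde x)=(n/x^2)^2f(x)$. We take the fibre product of the conic with its translate:
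\[
X:\ \begin{cases} z^2=h(x)\\ \tilde z^{\,2}=h(\tilde x).\end{cases}
\]
Base curves of genus one were used in a similar way, for other families, in \cite{RS07}.

\begin{lemma}\label{lem:GenusOne}
Suppose that
\begin{equation}\label{eq:Nondegenerate}
(\kappa+1)(\kappa+3)(\kappa^2-10\kappa-7)\neq0 .
\end{equation}
Then $X$ is a curve of genus one. It has the rational points $u_\pm$ given by $(x,z,\tilde z)=(r,s,\pm r)$, and $D=f(x)$ has a simple zero at each of them.
\end{lemma}

\begin{proof}
The discriminant of $h$ is $16n(\kappa+1)\neq0$, and $h(0)=\delta\neq0$. So each of $h(x)$ and $h(\tilde x)$ has two simple zeros and one double pole on the $x$-line. Suppose that they have a common zero $x$. If $x\neq\tilde x$, these are the two roots of $h$; then $n=-\delta/3$ and $\kappa=-3$. If $x=\tilde x$, then $x^2=n$ and $2mx=3n-\delta$; squaring gives $4(\kappa+4)=(3-\kappa)^2$, that is, $\kappa^2-10\kappa-7=0$. Both cases are excluded. Hence $X$ is a geometrically connected $(\Z/2\Z)^2$-cover of $\PP^1$ branched at four points, and it has genus one.

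For $x=r$ we have $\tilde x=s$, $h(r)=s^2$ and $h(s)=r^2$. These values are nonzero squares, so $u_\pm\in X(k)$ and the cover is unramified above $x=r$.
\end{proof}

\begin{proposition}\label{prop:ThreePointsGenusOne}
Assume \eqref{eq:Nondegenerate}. The points
\[
P_0=(x,1),\qquad P_1=\left(\frac{m-x+z}{2},\,1\right),\qquad P_2=\left(\frac{m-\tilde x+\tilde z}{2},\,\frac{n}{x^2}\right)
\]
of $E^D(k(X))$ are linearly independent over $\Z$.
\end{proposition}

\begin{proof}
We have
\[
\omega(P_0)=dx,\qquad 2\omega(P_1)=dz-dx,\qquad 2\omega(P_2)=\frac{x^2}{n}\,d\tilde z+dx .
\]
The differentials $dx$, $dz$ and $x^2d\tilde z$ are nonzero, and the Galois group of $X\to\PP^1$ acts on them through three different characters. They are therefore linearly independent, and Lemma \ref{lem:Differentials} applies.
\end{proof}

\subsubsection{Finding infinitely many points on the base curve}
Consider the curve
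\[
A_\kappa:\ Y^2=T\bigl(T+16(\kappa+1)\bigr)\bigl(T+(\kappa+3)^2\bigr).
\]
Since $(\kappa+3)^2-16(\kappa+1)=\kappa^2-10\kappa-7$, it is an elliptic curve precisely when \eqref{eq:Nondegenerate} holds.

\begin{lemma}\label{lem:Map}
Assume \eqref{eq:Nondegenerate}. There are a $k$-morphism $\psi:X\to A_\kappa$ and a point $R\in A_\kappa(k)$ with $T(R)=4/\kappa$ such that $\psi(u_\pm)=\pm R$. If $R$ has infinite order, then $X(k)$ is infinite.
\end{lemma}

\begin{proof}
Put $v=x+\tilde x$ and $c=\delta-3n$, so that $(x-\tilde x)^2=v^2-4n$. The value at $(x,\tilde x)$ of the polar form of $h$ is $-3x\tilde x+m(x+\tilde x)+\delta=mv+c$. Hence
\begin{equation}\label{eq:Id1}
h(x)h(\tilde x)+(m^2+3\delta)(v^2-4n)=(mv+c)^2 .
\end{equation}
Using this and $(\delta+3n)^2=c^2+12n\delta$, we also get
\begin{equation}\label{eq:Id2}
\begin{aligned}
4n\,h(x)h(\tilde x)+(\delta+3n)^2(v^2-4n)&=4n(mv+c)^2+(c^2-4nm^2)(v^2-4n)\\
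&=(cv+4mn)^2 .
\end{aligned}
\end{equation}
Let $T=4z^2\tilde z^{\,2}/\bigl(n(x-\tilde x)^2\bigr)$. As $m^2+3\delta=4n(\kappa+1)$ and $\delta+3n=n(\kappa+3)$, equations \eqref{eq:Id1} and \eqref{eq:Id2} become
\[
T+16(\kappa+1)=\frac{4(mv+c)^2}{n(x-\tilde x)^2},\qquad
T+(\kappa+3)^2=\frac{(cv+4mn)^2}{n^2(x-\tilde x)^2}.
\]
We may therefore define $\psi=(T,Y)$, with
\[
Y=\frac{4z\tilde z\,(mv+c)(cv+4mn)}{n^2(x-\tilde x)^3}.
\]
At both points $u_\pm$ the function $T$ takes the value $4n/\delta=4/\kappa$, while $Y$ takes opposite values. This proves the first assertion, with $R=\psi(u_+)$.

The induced homomorphism $\operatorname{Jac}(X)\to A_\kappa$ sends the class of $u_+-u_-$ to $2R$. Since $X$ has a rational point it is isomorphic to its Jacobian, and the second assertion follows.
\end{proof}

\begin{lemma}\label{lem:InfiniteOrder}
Let $k=\Q$ and let $r,s$ be coprime integers. Suppose either that $r>0>s$ and $r-s\geq3$, or that $(r,s)=(1,2)$. Then \eqref{eq:Nondegenerate} holds and $R$ has infinite order.
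\end{lemma}

\begin{proof}
In the first case $\kappa\leq-4$ and in the second $\kappa=1/2$, so \eqref{eq:Nondegenerate} holds. In the coordinates $T'=n^2T$, $Y'=n^3Y$, the curve $A_\kappa$ has the equation
\[
Y'^2=T'\bigl(T'+16n(\delta+n)\bigr)\bigl(T'+(\delta+3n)^2\bigr),
\]
and $T'(R)=4n^3/\delta$. The coefficients are integers, so by the Nagell--Lutz theorem every nonzero rational torsion point has integer coordinates. The integer $\delta=(r-s)^2$ is prime to $n$. In the first case $\delta\geq9$, so $T'(R)$ is not an integer. In the second case the curve is $Y'^2=T'(T'+96)(T'+49)$ and $\pm R=(32,\pm576)$, whence $T'(2R)=(115/36)^2$, which again is not an integer.
\end{proof}

We can now prove our second main result.

\begin{theorem}\label{thm:TwoTorsion}
Every elliptic curve $E/\Q$ with $E[2]\subseteq E(\Q)$ has infinitely many quadratic twists of rank at least $3$. Over any number field $k$, the same holds for all $E/k$ with $E[2]\subseteq E(k)$ whose $j$-invariant lies outside a finite set depending only on $k$.
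\end{theorem}

\begin{proof}
Suppose that \eqref{eq:Nondegenerate} holds and that $R$ has infinite order. Then $X(k)$ is infinite by Lemma \ref{lem:Map}. By Propositions \ref{prop:ThreePointsGenusOne} and \ref{prop:Spec}, the curve $E^{D(u)}$ has rank at least $3$ for all but finitely many $u\in X(k)$. By Lemmas \ref{lem:GenusOne} and \ref{lem:Classes}(b), this gives infinitely many twists. It remains to arrange the two hypotheses. We are free to translate the roots of $f$, and also to multiply them by a common factor, as this replaces $E$ by a quadratic twist.

Let $k=\Q$. Move the middle root to $0$, and scale so that the other two are coprime integers $r>0>s$. If $r-s\geq3$ we apply Lemma \ref{lem:InfiniteOrder}. Otherwise the roots are $-1,0,1$; we translate them to $0,1,2$ and apply the same lemma.

For general $k$, normalize $(r,s)=(1,\lambda)$ with $\lambda\in k$. Condition \eqref{eq:Nondegenerate} excludes finitely many $\lambda$. If we regard $\lambda$ as a variable, the formulas of Lemma \ref{lem:Map} define a point $R\in A_\kappa(\Q(\lambda))$. It has infinite order, since its specialization at $\lambda=2$ does. By Merel's theorem \cite{Mer} there is an integer $M\geq1$ that kills the $k$-rational torsion of every elliptic curve over $k$. The nonzero point $MR$ specializes to zero for only finitely many $\lambda$, and for all other admissible $\lambda\in k$ the point $R$ has infinite order.
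\end{proof}

\section{Examples}\label{sect:Examples}
We now write out the twists produced by the two main constructions.

\subsection{Example 1}
Let $E:y^2=x^3+ax+b$ be an elliptic curve over $\Q$ with $ab\neq0$. We apply Theorem \ref{thm:Simultaneous} with $\alpha=(1,-1,1)$.

\textbf{The conic.} It is parametrized by $(w_1,w_2,w_3)=(1-t^2,1+t^2,2t)$. Writing $H=t^8+14t^4+1$, we find $p=-H$ and $q=-4t^2(1-t^4)^2$.

\textbf{The twist.} Since $N=-1$, we get
\[
g(t)=-ab\left(b^2H^3+16a^3t^4(1-t^4)^4\right).
\]

\textbf{The points.} Up to sign, \eqref{eq:Points} gives the two independent points
\[
\left(-\frac{bH}{4at^2(1+t^2)^2},\ \frac{1}{8a^2t^3(1+t^2)^3}\right),\qquad
\left(-\frac{bH}{a(1-t^4)^2},\ \frac{1}{a^2(1-t^4)^3}\right)
\]
on $E^g$, and the point
\[
\left(\frac{bH}{4at^2(1-t^2)^2},\ \frac{1}{8a^2t^3(1-t^2)^3}\right)
\]
on $E^{-g}$. Multiplying the last ordinate by $i$ gives a point of infinite order on $E^g$ that is negated by complex conjugation. Hence $E^g$ has rank at least $3$ over $\Q(i)(t)$.

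\subsection{Example 2}
Let $E:y^2=x(x-1)(x-2)$, the curve that needed separate treatment in Lemma \ref{lem:InfiniteOrder}. Twists of rank at least $3$ of this curve are already known \cite[\S4]{RS01}; we choose it because the numbers involved are small.

\textbf{The base curve.} We have $h(x)=-3x^2+6x+1$ and $\tilde x=2/x$. The curve $X$ contains the point
\[
u:\ (x,z,\tilde z)=\left(\frac{518}{403},\frac{781}{403},\frac{454}{259}\right).
\]

\textbf{The twist.} Modulo squares, $D(u)$ equals $d=-5\cdot7\cdot13\cdot23\cdot31\cdot37$.

\textbf{The points.} The points $P_0(u),P_1(u),P_2(u)$ have abscissae $518/403$, $736/403$ and $414/259$. Their images under the $2$-descent map $(x,y)\mapsto(d\cdot x,\ d\cdot(x-1))\in(\Q^\times/\Q^{\times2})^2$ are
\[
(-2\cdot5\cdot23,\ -7\cdot37),\qquad(-2\cdot5\cdot7\cdot37,\ -5\cdot7\cdot23),\qquad(-2\cdot5\cdot13\cdot31,\ -13\cdot23),
\]
and the image of $E^d[2]$ is generated by $(2,-d)$ and $(d,-1)$. The valuations of the second coordinate at $31$, $13$, $37$ and $5$, taken in this order, show that these five classes are independent. This confirms that $\rk E^d(\Q)\geq3$.

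\end{document}
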